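\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\les}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\ve}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\bra}[1]{\langle #1\rangle}
\newcommand{\Hh}{H^{1/2}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\bD}{\mathbf D}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fe}{\mathfrak e}
\newcommand{\sm}{\mathsf m}
\newcommand{\sw}{\mathsf w}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
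\DeclareMathOperator{\Op}{Op}

\begin{document}
\title[Large data modified scattering]{Large data modified scattering for semi-relativistic Hartree equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the semi-relativistic Hartree equation with Coulomb potential in dimensions $d\ge2$. For the repulsive interaction we prove modified scattering, with an explicit logarithmic phase, for all data satisfying $\bra x^{1/2}u_0\in\Hh$. Earlier results required small data of high regularity. Without the weight, modified scattering holds on a dense $G_\delta$ subset of the energy space with a phase depending on the solution, while the logarithmic law holds only on a meagre set. The main ingredients are a relativistic substitute for the pseudo-conformal identity and a weighted energy estimate near the light cone.
\end{abstract}
\maketitle

\section{Introduction}
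\subsection{The equation and previous results}
This paper concerns the long time behavior of solutions to
\begin{equation}\label{eq}
-i\partial_tu+\sqrt{1-\Delta}\,u=\lam\big(|x|^{-1}*|u|^2\big)u\quad\text{in }\R\times\R^d,\qquad u(0)=u_0,
\end{equation}
where $d\ge2$ and $\lam\in\R\setminus\{0\}$. For $d=3$ and $\lam>0$ this is the boson star equation. The flow conserves the $L^2$ norm and the energy
\[
E=\|u\|_{\Hh}^2-\lam\cP,\qquad \cP(t)=\frac12\iint\frac{|u(t,x)|^2|u(t,x')|^2}{|x-x'|}\,dx\,dx',
\]
so the interaction is repulsive when $\lam<0$. The problem is locally well-posed in $\Hh$, with persistence of regularity. For $\lam<0$ all solutions are global and bounded in $\Hh$; see \cite{Len,CO}.

The potential generated by a dispersing solution has size $t^{-1}$, and one expects it to produce a logarithmic phase. For small solutions of the Schr\"odinger--Hartree equation this was proved in \cite{HN}, and by another method in \cite{KP}. For \eqref{eq} it was proved by Pusateri \cite{Pus} when $d=3$. Kwon, Lee and Yang \cite{KLY} treated $d=2$, for both signs of $\lam$, assuming
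\begin{equation}\label{KLY}
\|u_0\|_{H^n}+\|\bra x^2u_0\|_{H^2}+\|\bra\xi^{n/100}\widehat{u_0}\|_{L^\infty}\ll1,\qquad n\ge1000 .
\end{equation}
A similar small data theorem for the planar Dirac--Hartree equation is in \cite{LY}. Maximal velocity bounds for the boson star equation, and scattering for short-range interactions, are studied in \cite{BFG}.

For large data, Hirata \cite{Hir} obtained weak convergence of a corrected profile for the Schr\"odinger--Hartree equation. Recently Xie \cite{Xie} proved modified scattering in $L^2$ for that equation when $d=3$, the interaction is repulsive, $u_0\in H^1$ and $xu_0\in L^2$. That proof starts from the pseudo-conformal identity, which \eqref{eq} does not possess. We know of no earlier large data modified scattering result for \eqref{eq}.

\subsection{Main results and ideas}
Let $v(\xi)=\xi/\bra\xi$ be the group velocity.

\begin{thm}\label{T1}
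Let $d\ge2$, $\lam<0$ and $\bra x^{1/2}u_0\in\Hh(\R^d)$. Then $\cP(t)\les\bra t^{-1}$ for $t\geq0$, and there is $u_+\in\Hh$ with $\|u_+\|_{L^2}=\|u_0\|_{L^2}$ such that, for every $s<\frac12$,
\begin{equation}\label{log}
\lim_{t\to\infty}\big\|u(t)-e^{i\lam V_+(v(D))\log t}e^{-it\bra D}u_+\big\|_{H^s}=0,\qquad
V_+(y)=\frac1{(2\pi)^d}\int\frac{|\widehat{u_+}(\xi)|^2}{|y-v(\xi)|}\,d\xi .
\end{equation}
If $\lam>0$, the same conclusion holds for every global solution with $\bra x^{1/2}u_0\in\Hh$ and $\sup_{t\ge0}(\|u(t)\|_{\Hh}+t\cP(t))<\infty$.
\end{thm}

It is natural to ask whether the weight can be removed. Fix a smooth radial cutoff $0\le\zeta\le1$, equal to $1$ for $|z|\le\frac12$ and supported in $|z|<1$. Put
\[
K_{<r}(z)=\frac{\zeta(z/r)}{|z|},\quad K_{>r}(z)=\frac{1-\zeta(z/r)}{|z|},\quad
B(t,y)=\lam\int_1^t\!\!\int K_{>s^{9/10}}(sy-x)|u(s,x)|^2dx\,ds .
\]

\begin{thm}\label{T2}
Let $d\ge2$ and $\lam<0$.
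\begin{enumerate}
\item[(i)] For every $u_0\in\Hh$, the profile $e^{-iB(t,v(D))}e^{it\bra D}u(t)$ converges weakly in $\Hh$ as $t\to\infty$.
\item[(ii)] The data for which it converges strongly in $H^s$ for all $s<\frac12$ form a dense $G_\delta$ subset $\cG$ of $\Hh$.
\item[(iii)] The data for which \eqref{log} holds with some $u_+$ form a meagre subset of $\Hh$.
\end{enumerate}
\end{thm}

\begin{rem}
In the repulsive case, Theorem \ref{T1} removes the smallness in \eqref{KLY}, lowers the regularity to that of the energy, and lowers the weight from $2$ to $\frac12$. The norm $\||x|^{1/2}u_0\|_{L^2}$ is scale invariant for the non-relativistic equation. By Theorem \ref{T2}(iii), the weight cannot simply be dropped. The decay of $\cP$ is sharp: the proof and Fatou's lemma give $\liminf t\cP(t)>0$ for $u_0\ne0$.
\end{rem}

\begin{rem}
We do not obtain the pointwise decay or the rate of convergence that \cite{KLY} gives under \eqref{KLY}; our data need not be bounded. We leave open the endpoint $s=\frac12$ and the question whether $\cG=\Hh$. For $\lam>0$ our result is conditional. Its hypothesis holds for the solutions of \cite{KLY} and fails for solitary waves \cite{FJL}.
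\end{rem}

We now describe the proof. With $\mathcal A=\frac12(x\cdot D+D\cdot x)$, the virial identity reads
\begin{equation}\label{virial}
\frac d{dt}\big[tE-(\mathcal Au,u)\big]=(\bra D^{-1}u,u).
\end{equation}
For a classical particle inside the light cone, $\tau=\sqrt{t^2-|x|^2}$ satisfies
\[
\partial_t\tau+v(\xi)\cdot\nabla\tau\ge\bra\xi^{-1},\qquad t\bra\xi-x\cdot\xi\ge\tau .
\]
This suggests that $tE-((\mathcal A+\tau)u,u)$ decreases and dominates $-\lam t\cP$. It will replace the pseudo-conformal energy of \cite{GV}. Its dissipation gives a propagation estimate of the type introduced by Graf \cite{Gr}.

The main difficulty lies at the cone. The Coulomb interaction is instantaneous, so it can carry energy across the cone, and the resulting error is not small. We control it by a weighted energy in the spirit of Alinhac's ghost weight \cite{Al}. The weight has relative size $e^{-k}$ on the bulk of the data. A monotonicity property of the exterior mass shows that the interaction amplifies the weighted energy by at most $e^{C\sqrt k}$. Taking $k$ large closes the estimate.

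Finally we test the solution against approximate solutions, as in \cite{IT}. To see that no mass is lost in the weak limit, we use a truncated copy of the solution at a late time as the test function. Such a pairing also appears in \cite{Xie}, where the amplitude is truncated by means of an entropy bound. Here we truncate where the Coulomb potential is large, which works in every dimension.

\subsection*{Notations}
We write $D=-i\nabla$ and $\widehat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$. The letters $\om$ and $v$ denote both the symbols $\bra\xi$, $v(\xi)$ and the corresponding multipliers. We set $(f,g)=\int f\bar g$, $\|f\|=\|f\|_{L^2}$, $\|f\|_{H^s}=\|\om^sf\|$ and $\bra X_u=(Xu,u)$. Also $\rho=|u|^2$ and $W=|x|^{-1}*\rho$. With $\bD X=\partial_tX+i[\om,X]$,
\[
\tfrac d{dt}\bra X_u=\bra{\bD X-i\lam[W,X]}_u .
\]
Identity \eqref{virial} follows from this and $\int\rho\,x\cdot\nabla W=-\cP$. Kato's inequality $\int|x|^{-1}|f|^2\les\|f\|_{\Hh}^2$ gives $\|W\|_{L^\infty}\les\|u\|_{\Hh}^2$.

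\section{Time decay estimates}
Let $\upsilon$ be smooth with $0\le\upsilon'\le1$, $\upsilon(r)=r$ for $r\le2$, and $\upsilon$ constant for $r\ge3$. Put $Y(y)=\upsilon(|y|)y/|y|$. As an operator, $Y$ is multiplication by $Y(x/t)$.

\begin{prop}[Time decay]\label{decay}
Let $u$ be a global solution such that, for all $t\ge0$,
\begin{equation}\label{apriori}
\|\bra x^{1/2}u_0\|_{\Hh}\le A,\qquad\|u(t)\|_{\Hh}\le A,\qquad\lam t\cP(t)\le A .
\end{equation}
Then
\begin{equation}\label{dec}
\sup_{t\ge0}t\cP(t)+\int_1^\infty\|(Y-v)u(t)\|^2dt\le C(A,\lam,d).
\end{equation}
\end{prop}

The hypotheses of Theorem \ref{T1} imply \eqref{apriori} for some $A$. Schwartz data give Schwartz solutions, by persistence of regularity and commutation with $x^\alpha$. By continuous dependence, it suffices to treat a Schwartz solution satisfying \eqref{apriori} on a finite interval, with constants independent of the interval.

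We use two large parameters. First $k$ is chosen, and then $R\ge e^k$ is taken large in terms of $k$. \emph{Constants may depend on $A,\lam,d$. They are independent of $R$ and $t$, and also of $k$ unless this is indicated.} In Sections 2 and 3 we translate time so that the data are given at $t_0=5R$. This is harmless because $|Y(x/(t+t_0))-Y(x/t)|\les t_0/t$. The last condition in \eqref{apriori} now gives $\lam t\cP(t)\le CR$ for $t\geq t_0$.

\subsection{Symbolic calculus}
Let $\ell(x)\ge1$ satisfy $|\partial^\alpha\ell|\les\ell^{1-|\alpha|}$. The metric $\ell^{-2}dx^2+\om^{-2}d\xi^2$ is slowly varying and temperate, with Planck function $h=(\ell\om)^{-1}$. A \emph{weight} is a function $\sm=\sw(x)\om^j$ with $\sw>0$, $|\partial^\alpha\sw|\les\sw\ell^{-|\alpha|}$ and $\sw(x)\les\bra{x-x'}^C\sw(x')$. The class $S(\sm)$ is defined by $|\partial_x^\alpha\partial_\xi^\beta a|\les\sm\ell^{-|\alpha|}\om^{-|\beta|}$, and $a^w$ is the Weyl quantization.

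We use three results from \cite[Theorems 18.5.4, 18.6.3, 18.6.8]{Ho}: the composition formula; the $L^2$ boundedness of $\Op S(1)$; and the Fefferman--Phong inequality, which says that $a^w\ge-C$ if $0\le a\in S(h^{-2})$. The constants depend only on finitely many of the bounds above.

Write $X\simeq a$ in $S(\sm)$ if $a\in S(\sm)$ is real and $X-a^w\in\Op S(\sm h^2)$. In a product of operators with real Weyl symbols, the correction of relative order $h$ is purely imaginary. Hence the symmetric part of the product is $\simeq$ the product of the symbols. Likewise $i[\om,f]\simeq v\cdot\nabla f$ in $S(\sw/\ell)$ for real $f(x)\in S(\sw)$.

\begin{lemma}\label{FP}
{\rm(a)} Let $\ell\ge R$ and let $X\simeq a$ in $S(\sm)$ be symmetric. If $a\ge cR^2\sm h^2$, then $X\ge0$, provided $R$ is large in terms of $c$ and the symbol bounds.

{\rm(b)} Let $\ell=t\geq1$. If $a,a_1,\dots,a_n\in S(\om)$ are real and $|a|\les\sum|a_i|$, then $\|a^wf\|\les\sum\|a_i^wf\|+t^{-1}\|f\|$.
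\end{lemma}
\begin{proof}
(a) The operator $Q=\sw^{-1/2}\ell\,\om^{1-j/2}$ is a bijection of the Schwartz space, and $Q^*XQ\simeq a/(\sm h^2)$ in $S(h^{-2})$. Apply the Fefferman--Phong inequality to $a/(\sm h^2)-cR^2$ to get $Q^*XQ\ge cR^2-C$.
For (b), apply it to $t^2(C\sum a_i^2-a^2)$.
\end{proof}

\subsection{A Lyapunov functional}
Define
\[
\Xi(y)=1-2\int_0^{|y|}\upsilon(r)\,dr,\qquad \si=\frac tR\,\Xi\Big(\frac xt\Big),\qquad\ell=R\bra\si .
\]
Thus $R\si=(t^2-|x|^2)/t$ for $|x|\le2t$. Everywhere $\si\le t/R$ and $\ell\les t+|x|$. We have
\[
R\nabla\si=-2Y,\qquad R\partial_t\si=1+|Y|^2+\beta,
\]
where $\beta$ is a radial function of $y=x/t$ with $\beta(0)=0$ and $\beta'(r)=2(r-\upsilon)\upsilon'$. In particular $\beta=0$ for $|y|\le2$, and $0\le\beta\les|Y-v|$. Since $1-|v|^2=\om^{-2}$,
\begin{equation}\label{q}
R(\partial_t+v\cdot\nabla)\si=\fq:=|Y-v|^2+\om^{-2}+\beta .
\end{equation}
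Fix smooth functions $\mu,\Gamma$ on $\R$ with $\mu'<0<\Gamma'$ and
\[
\mu=\si^{-1},\ \ \Gamma=\si-\si^{-1/2}\quad(\si\ge2),\qquad
\mu=2+\si^{-1},\ \ \Gamma=1-\si^{-1}\quad(\si\le-10).
\]
Set
\[
\Phi(\si)=\frac1{1+e^{k(\si-3)}}+e^{-k}\mu(\si)^3,\qquad\Psi(\si)=\int_\si^\infty\Phi .
\]
Then
\begin{equation}\label{Phi}
|\Phi'|\les k\Phi,\qquad\Phi\les k\Psi,\qquad\Phi\ge\tfrac12\ \ (\si\le3),\qquad\Phi\les e^{-k}\si^{-3}\ \ (\si\ge4).
\end{equation}
With constants depending on $k$, we have $\Phi\sim\mu^3$ and $\Psi\sim\bra\si\Phi$. Moreover each $F\in\{\mu,\Phi,\Psi\}$ defines a weight $F(\si)$ and satisfies $-F'\gtrsim_k\bra\si^{-2}F$. We use the functions of $(t,x)$
\[
\phi=\Phi(\si),\qquad\psi=R\Psi(\si),\qquad G=\sqrt{Rt\,\Gamma(\si)},
\]
and the quantities
\begin{gather*}
\Lambda=tE-\bra{\mathcal A+G}_u,\qquad\cE=\re(\om u,\psi u),\qquad M_\mu=\int\mu(\si)\rho,\qquad M_\phi=\int\phi\rho,\\
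\cD=\|\phi^{1/2}(Y-v)u\|_{\Hh}^2+\|\phi^{1/2}\om^{-1}u\|_{\Hh}^2 .
\end{gather*}
The form $\cD$ is the expectation of an operator $\simeq\phi\om(|Y-v|^2+\om^{-2})$ in $S(\phi\om)$. Below, the dependence of the symbol bounds on $k$ affects only how large $R$ must be in Lemma \ref{FP}(a).

\begin{lemma}\label{lyap}
The quantities $M_\mu$, $M_\phi$ and $\int\psi\rho$ are nonincreasing in $t$, and
\begin{gather}
0\le\cE\le2\|\psi^{1/2}u\|_{\Hh}^2,\qquad M_\phi^2\les kR^{-1}\cE\cD,\label{L1}\\
\Lambda'\le-c\sqrt{R/t}\,M_\mu-c\|(Y-v)u\|^2+C\cD,\label{L2}\\
\Lambda\ge-\lam t\cP-C\cE.\label{L3}
\end{gather}
\end{lemma}
\begin{proof}
For $F\in\{\mu,\Phi,\Psi\}$, \eqref{q} gives $-\bD F(\si)\simeq R^{-1}|F'|\fq$ in $S(F/\ell)$. This symbol is $\gtrsim_kR^2(F/\ell)h^2$, so $\bD F(\si)\le0$. Since $W$ commutes with $F(\si)$, the monotonicity follows.

Comparing symbols by Lemma \ref{FP}(a) and \eqref{Phi} gives the first part of \eqref{L1}, together with
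\begin{equation}\label{L4}
\|\phi^{1/2}u\|_{\Hh}^2\les kR^{-1}\cE,\qquad\|\phi^{1/2}u\|_{H^{-1/2}}^2\le2\cD .
\end{equation}
The second part of \eqref{L1} follows by Cauchy--Schwarz.

\smallskip\noindent\emph{Proof of \eqref{L2}.}
By \eqref{virial}, $\Lambda'=\bra{\om^{-1}-\bD G}_u$. In $S(\sm)$ with $\sm=1+G/\ell$ we have
\[
\bD G\simeq\Pi\fq+\Theta,\qquad\Pi=\frac{\Gamma'}2\sqrt{\frac t{R\Gamma}},\qquad\Theta=\frac12\sqrt{\frac{R\Gamma}t}.
\]
Since $4\Pi\Theta=\Gamma'$, we have $\Pi\om^{-2}+\Theta\ge\sqrt{\Gamma'}\,\om^{-1}$. For $\si\ge2$, $\Gamma'=1+\frac12\si^{-3/2}$, and hence
\[
\Pi\fq+\Theta-\om^{-1}\ge\Pi|Y-v|^2+c\si^{-3/2}(\Pi\om^{-2}+\Theta).
\]
In this region $\Pi\sim\sm\gtrsim1$ and $\si^{-3/2}\Theta\sim\sqrt{R/t}\,\mu$. For $\si\le2$ we have instead $\phi\ge\frac12$, $\Theta\sim\sqrt{R/t}\,\mu$ and $\Pi\gtrsim\sm\bra\si^{-2}$. So in both regions, for small $c$,
\[
\Pi\fq+\Theta-\om^{-1}+2\phi\big(|Y-v|^2+\om^{-1}\big)-c\sqrt{R/t}\,\mu-c|Y-v|^2\gtrsim\sm\bra\si^{-2}\om^{-2}=R^2\sm h^2 .
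\]
Lemma \ref{FP}(a) and \eqref{L4} give \eqref{L2}.

\smallskip\noindent\emph{Proof of \eqref{L3}.}
We apply Lemma \ref{FP}(a) to $a=t\om-x\cdot\xi-G+C\psi\om$ with $\sm=(t^2+|x|^2)^{1/2}\om$. It suffices to show $a\gtrsim(t+|x|)\bra\si^{-2}\om^{-1}$. For $\si\ge2$ we have $|x|<t$ and
\[
t\om-x\cdot\xi=\frac\om2(t\fq+R\si)\ge\frac t{2\om}+\frac{R\si\om}2,\qquad G\le\frac\Gamma\si\,\frac t{2\om}+\frac{R\si\om}2 .
\]
Thus $a\ge\si^{-3/2}t/(2\om)$. For $\si\le2$ we use
\[
t\om-x\cdot\xi\ge\frac t{2\om}-(|x|-t)_+\om,\qquad G\le\frac t{4\om}+R\Gamma\om,\qquad\psi\ge\frac R2(3-\si)\gtrsim R+(|x|-t)_+ .
\]
These give $a\gtrsim(t+|x|)/\om$ if $C$ is large.
\end{proof}

\subsection{Proof of Proposition \ref{decay}}
Proposition \ref{energy} below shows that
\begin{equation}\label{Z}
\cE(t)+\int_{t_0}^t\cD\,ds\le Z(t):=C_0\Big(e^{-k}R+\int_{t_0}^tI\,ds\Big),\qquad I=\iint\frac{\phi(x)\rho(x)\rho(x')}{\bra{x-x'}}\,dx\,dx',
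\end{equation}
with $C_0$ independent of $k$ and $R$. For large $k$ we have $Z(t_0)<R$. Suppose that $Z\le R$ on $[t_0,t_1]$. Since $\Lambda(t_0)\le CR$, \eqref{L2} and \eqref{L3} give
\begin{equation}\label{boot}
\sup_{[t_0,t_1]}t\cP+\int_{t_0}^{t_1}\Big(\sqrt{R/t}\,M_\mu+\|(Y-v)u\|^2\Big)dt\les R .
\end{equation}
As $M_\mu$ is bounded and nonincreasing, it follows that $M_\mu\les\sqrt{R/t}$ on $[t_0,t_1]$. Therefore
\begin{equation}\label{Mmu}
\int_{t_0}^{t_1}\frac{M_\mu}{\sqrt{t-t_0}}\,dt\les\sqrt R,\qquad\int_{t_0}^{t_1}M_\mu^2\,dt\les R .
\end{equation}
The monotonicity of $M_\phi$, \eqref{L1} and \eqref{Z} give
\[
(t-t_0)M_\phi(t)^2\le\int_{t_0}^tM_\phi^2\,ds\les kR^{-1}Z(t)^2 .
\]
Next, $\mu(\si(x))\les\bra{x-x'}\mu(\si(x'))$. By \eqref{Phi}, $\phi/\mu\les\phi+e^{-k}\mu$. Hence
\[
Z'=C_0I\les M_\mu\int\frac\phi\mu\,\rho\les\sqrt{\frac kR}\,\frac{M_\mu}{\sqrt{t-t_0}}\,Z+e^{-k}M_\mu^2 .
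\]
Gronwall's inequality and \eqref{Mmu} yield $Z(t_1)\le Ce^{-k+C\sqrt k}R$. Fix $k$ so that this is at most $R/2$, and then fix $R$. By continuity, $Z\le R$ on the whole interval, and \eqref{boot} proves the proposition.\qed

\section{Weighted energy estimate}
\begin{prop}[Weighted energy estimate]\label{energy}
If $R$ is large in terms of $k$, then \eqref{Z} holds with $C_0=C_0(A,\lam,d)$.
\end{prop}

\subsection{Useful inequalities}
Uniformly in $k$, for large $R$,
\begin{equation}\label{unit}
\begin{gathered}
|\nabla\phi|+|\nabla\psi|+|\nabla^2\psi|\les\phi,\qquad\phi(x)\les\bra{x-x'}^4\phi(x'),\\
|\psi(x)-\psi(x')|\les(\phi(x)+\phi(x'))|x-x'| .
\end{gathered}
\end{equation}
The first bound follows from \eqref{Phi}, and the last from the monotonicity of $\Phi$. For the second, use $|\nabla\log\phi|\les k/R$ when $|x-x'|\le R/k$. Otherwise use $\phi(x)/\phi(x')\le C_k\bra{x-x'}^3$ and take $R\ge kC_k$.

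\begin{lemma}\label{useful}
{\rm(a)} If $|F|+|x||\nabla F|\le1$, then $\|Ff\|_{\Hh}\les\|f\|_{\Hh}$.

{\rm(b)} We have $\|i[\om,F]-\nabla F\cdot v\|_{L^2\to L^2}\les\|\nabla^2F\|_{L^\infty}$.

{\rm(c)} Let $\sw_1,\sw_2>0$ satisfy $|\nabla\sw_i|\les\sw_i$ and $\sw_i(x)\les\bra{x-x'}^5\sw_i(x')$. If $|\nabla F|+|\nabla^2F|\les\sw_1$, then $\|\sw_2[\om,F]f\|\les\|\sw_1\sw_2f\|$.
\end{lemma}
\begin{proof}
For (a), note that $\int|F(x)-F(x')|^2|x-x'|^{-d-1}dx'\les|x|^{-1}$. Now use the difference quotient form of the $\Hh$ norm and Kato's inequality.

Off the diagonal, the kernels of $\om$ and $v$ are $O(|z|^{-d-1}e^{-|z|/2})$ and $O(|z|^{-d}e^{-|z|/2})$, where $z=x-x'$. By Taylor's formula, the kernel of $i[\om,F]-\nabla F\cdot v$ is
\[
O\Big(|z|^{1-d}e^{-|z|/2}\sup_{[x,x']}|\nabla^2F|\Big).
\]
Schur's test gives (b), and also the weighted bound for this part in (c). Finally, for $\sw=\sw_1\sw_2$ the kernel of $\sw v\sw^{-1}-v$ is $O(|z|^{1-d}e^{-|z|/4})$, so $\|\sw vf\|\les\|\sw f\|$.
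\end{proof}

\begin{lemma}\label{rlem}
Let $\mathcal R=i[\om,\psi]-\nabla\psi\cdot v$ and
\[
\mathbf r=\big((Y-v)u,\ \om^{-1}u,\ (1-|Y|^2+\beta)u,\ \phi^{-1}\mathcal Ru\big).
\]
Then $\|\phi^{1/2}\mathbf r\|_{\Hh}^2\les\cD$.
\end{lemma}
\begin{proof}
The first two components define $\cD$. For the third, use Lemma \ref{FP}(a) and $|1-|Y|^2+\beta|\les|Y-v|+\om^{-2}$. For the last, $\mathcal R\in\Op S(\psi\ell^{-2}\om^{-1})$. Hence $\phi^{-1/2}\mathcal R\om\phi^{-1/2}$ has norm at most $C_k/R\le1$ on $\Hh$.
\end{proof}

\subsection{Proof of Proposition \ref{energy}}
Put $\mathcal X=\cE-\frac\lam2\int\psi W\rho$. We will prove
\begin{equation}\label{X}
\mathcal X'\le-\tfrac14\cD+CI .
\end{equation}
This suffices. Indeed, $\psi(t_0,x)\les e^{-k}R+|x|$ by \eqref{Phi}, since $\si\ge4$ for $|x|\le R$ at time $t_0$. Also $|\nabla\psi|\les\psi$. Thus
\[
\cE(t_0)\le2\|\psi^{1/2}u_0\|_{\Hh}^2\les e^{-k}R+1\les e^{-k}R .
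\]
Moreover $\int\psi W\rho\les\int\psi\rho\les e^{-k}R$ at all times, by Lemma \ref{lyap}. Integrating \eqref{X} gives \eqref{Z}.

We have $\bD\frac12(\psi\om+\om\psi)\simeq-\phi\om\fq$ in $S(\phi\om)$. By Lemma \ref{FP}(a), its expectation is at most $-\frac12\cD$. For the remaining terms we use
\[
\psi[\om,W]+[\om,W]\psi=2[\om,\psi W]-W[\om,\psi]-[\om,\psi]W
\]
and $\int F\partial_t\rho=\bra{i[\om,F]}_u$. This gives
\[
\mathcal X'\le-\tfrac12\cD-\lam\int\rho(x')\cN_{x'}\,dx',
\]
where, with $z=x-x'$, $K=|z|^{-1}$ and $f=(\psi(x')-\psi(x))K$,
\begin{equation}\label{N}
\cN_{x'}=\tfrac12\bra{i[\om,f]}_u+\re\big(i[\om,\psi]u,Ku\big)+\tfrac12\int K\,\partial_t\psi\,\rho\,dx .
\end{equation}
This expression is linear in $K$, and we split $K=K_{>1}+K_{<1}$.

\smallskip\noindent\underline{Estimates for $K_{>1}$.}
Let $\sw=(\phi(x)+\phi(x'))/\bra z$. By \eqref{unit}, $|\nabla f|+|\nabla^2f|\les\sw$. Apply Lemma \ref{useful}(c) to the first term of \eqref{N} with $(\sw_1,\sw_2)=(\sw,\sw^{-1/2})$, and to the second with $(\sw_1,\sw_2)=(\phi,(\phi\bra z)^{-1/2})$. Since $|\partial_t\psi|\les\phi$, all three terms are $O(\int\sw\rho\,dx)$. Their total contribution is $O(I)$.

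\smallskip\noindent\underline{Estimates for $K=K_{<1}$.}
Tile $\R^d$ by unit cubes $Q$, and let $\phi_Q$ be the value of $\phi$ at the center of $Q$. Let $\chi_Q$ be translates of a fixed test function, equal to $1$ within distance $2$ of $Q$. For $x'\in Q$ we claim that
\begin{equation}\label{short}
|\cN_{x'}|\les\mathfrak b:=\phi_Q\|\chi_Qu\|_{\Hh}\|\chi_Q\mathbf r\|_{\Hh}+\int_{|z|\le1}\phi\rho\,dx .
\end{equation}
Let $r$ be any component of $\mathbf r$. Let $F$ be supported in $|z|\le1$, with $|F|+|z||\nabla F|\les\phi_Q$. Lemma \ref{useful}(a) and Kato's inequality give
\begin{equation}\label{pair}
|(r,Fu)|+|(\partial_jr,Fu)|+\int K\phi|r||u|\les\mathfrak b .
\end{equation}
The function $f$ is such an $F$. We have $\bra{i[\om,f]}_u=2\im(\om u,fu)$ and
\[
\om u=\om^{-1}u+D\cdot((v-Y)u)+D\cdot(Yu).
\]
Therefore
\[
\bra{i[\om,f]}_u=\int(Y\cdot\nabla f-f\operatorname{div}Y)\rho+O(\mathfrak b)=\int(Y\cdot\nabla f)\rho+O(\mathfrak b).
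\]
Similarly, $i[\om,\psi]u=(Y\cdot\nabla\psi)u+\nabla\psi\cdot(v-Y)u+\mathcal Ru$. Inserting these in \eqref{N}, we find
\[
\cN_{x'}=\tfrac12\int K(\partial_t\psi+Y\cdot\nabla\psi)\rho+\tfrac12\int(\psi(x')-\psi(x))(Y\cdot\nabla K)\rho+O(\mathfrak b).
\]
The first integral is $O(\mathfrak b)$ by \eqref{pair}, because $\partial_t\psi+Y\cdot\nabla\psi=-\phi(1-|Y|^2+\beta)$. Since $\nabla\psi=2\phi Y$, Taylor's formula shows that the second term equals
\begin{equation}\label{main}
\int\phi\,\zeta(z)\frac{(Y\cdot z)^2}{|z|^3}\,\rho\,dx+O(\mathfrak b).
\end{equation}
We integrate by parts in the directions orthogonal to $Y$. Put
\[
\Omega_{ij}=Y_i\partial_j-Y_j\partial_i,\qquad F_{ij}=\phi\,\zeta(z)\frac{Y_iz_j-Y_jz_i}{|z|}.
\]
A direct computation gives, for $|z|\le1$,
\[
\sum_{i<j}\Omega_{ij}F_{ij}=\phi\,\zeta(z)\Big(\frac{(d-2)|Y|^2}{|z|}+\frac{(Y\cdot z)^2}{|z|^3}\Big)+O(\phi).
\]
Since $Y$ is a gradient, $\Omega_{ij}$ is divergence free. As $\partial_jv_i=\partial_iv_j$, we also have
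\[
\Omega_{ij}u=\partial_j((Y_i-v_i)u)-\partial_i((Y_j-v_j)u).
\]
Thus $\int(\Omega_{ij}F_{ij})\rho=-2\re(\Omega_{ij}u,F_{ij}u)=O(\mathfrak b)$ by \eqref{pair}. This bounds the nonnegative integral in \eqref{main}, and \eqref{short} follows.

It remains to sum over $Q$. Interpolation between $L^2$ and $H^1$, \eqref{unit} and Lemma \ref{rlem} give
\[
\sum_Q\|\chi_Qu\|_{\Hh}^2\les1,\qquad\sum_Q\phi_Q\|\chi_Q\mathbf r\|_{\Hh}^2\les\cD .
\]
Also $\phi_Q(\int_Q\rho)^2\les I$ for each $Q$. By Cauchy--Schwarz, the contribution of $K_{<1}$ is $O(I^{1/2}\cD^{1/2}+I)$. This proves \eqref{X}.\qed

\section{Modified scattering: proofs of Theorems \ref{T1} and \ref{T2}}
We return to the original time variable. Let $\BB$ be the open unit ball, and let $p(y)=y/\sqrt{1-|y|^2}$ be the inverse of $v$. For $b\in L^2(\BB)$ and $f\in L^2(\R^d)$ put
\[
\cT_tb(x)=t^{-d/2}e^{-i\sqrt{t^2-|x|^2}}\,b(x/t),\qquad
Jf(y)=\frac{e^{-i\pi d/4}}{(2\pi)^{d/2}}\bra{p(y)}^{\frac{d+2}2}\widehat f(p(y)).
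\]
Then $\cT_t$ is an isometry, $J:L^2(\R^d)\to L^2(\BB)$ is unitary, and $J\,a(v(D))=a(y)J$. Define
\[
w(t)=\cT_t^*u(t),\qquad\rho_t(y)=t^d|u(t,ty)|^2,\qquad V=|y|^{-1}*\rho_t,\qquad V_{\lessgtr\ve}=K_{\lessgtr\ve}*\rho_t .
\]
Thus $\rho_t=|w|^2$ on $\BB$, $V(t,y)=tW(t,ty)$ and $\int V\rho_t=2t\cP$. Also
\[
B(t)=\lam\int_1^tV_{>s^{-1/10}}(s)\,\frac{ds}s .
\]

\begin{prop}\label{scat}
Let $u$ be a global solution with $\sup_{t\geq0}\|u(t)\|_{\Hh}\le A$.

{\rm(a)} For $g\in C_c^\infty(\BB)$ and $t\ge T\ge2$,
\begin{equation}\label{weak}
\big|\big(e^{-iB(t)}w(t)-e^{-iB(T)}w(T),g\big)\big|\le C_{A,g}T^{-1/70}.
\end{equation}
Thus $e^{-iB}w$ has a weak limit $w_\infty$. Moreover $e^{-iB(t,v)}e^{it\om}u(t)\rightharpoonup J^{-1}w_\infty$ in $L^2$.

{\rm(b)} If \eqref{dec} holds, then $\|w_\infty\|=\|u_0\|$. Moreover, with $V_\infty=|y|^{-1}*|w_\infty|^2$, the function $B(t)-\lam V_\infty\log t$ converges in $L^1(\BB)$.
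\end{prop}

We deduce the theorems before proving this.

\begin{proof}[Proof of Theorem \ref{T1}]
By Propositions \ref{decay} and \ref{scat}, $e^{-iB(t,v)}e^{it\om}u(t)$ converges weakly with no loss of $L^2$ norm. Hence it converges strongly in $L^2$. Let $\theta=\lim(B(t)-\lam V_\infty\log t)$ and $u_+=J^{-1}(e^{i\theta}w_\infty)$. Then $V_+=V_\infty$, and \eqref{log} holds for $s=0$ by dominated convergence in measure. The uniform $\Hh$ bound gives $u_+\in\Hh$ and, by interpolation, \eqref{log} for all $s<\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Part (i) follows from Proposition \ref{scat}(a) and the $\Hh$ bound. The convergence is strong exactly when $\|w_\infty\|=\|u_0\|$. By \eqref{weak}, $u_0\mapsto(w_\infty,g)$ is a locally uniform limit of continuous functions on $\Hh$. So $\|w_\infty\|$ is lower semicontinuous, and
\[
\cG=\bigcap_{n\geq1}\big\{u_0:\|w_\infty\|>\|u_0\|-\tfrac1n\big\}
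\]
is a $G_\delta$ set. It contains all Schwartz data by Propositions \ref{decay} and \ref{scat}(b). This proves (ii).

For (iii), note that on $\cG$ the map $u_0\mapsto w_\infty$ is strongly continuous. Hence so are $u_0\mapsto V_\infty\in L^1(\BB)$ and, for each $t$, the map from $u_0$ to
\[
F(t)=e^{-i\lam V_\infty(v)\log t}e^{it\om}u(t)\in L^2 .
\]
If $u_0\in\cG$ satisfies \eqref{log}, then $|Ju_+|=|w_\infty|$, so $V_+=V_\infty$ and $F(t)$ converges. Thus $u_0$ lies in one of the relatively closed sets
\[
\mathcal F_n=\{u_0\in\cG:\|F(t)-F(n)\|\le\tfrac14\|u_0\|\text{ for all }t\ge n\}.
\]
It suffices to show that $\mathcal F_n$ has empty interior in $\cG$.

Otherwise, there are a Schwartz function $u_0\ne0$ and $0<\delta<1$ such that all $u_0^j=u_0+\delta u_0(\cdot-je_1)$ lie in $\mathcal F_n$. The solutions $u^j$ are bounded in $L^\infty\Hh$, and their time derivatives are bounded in $L^\infty H^{-1/2}$. By compactness, subsequences converge in $L^2_{\rm loc}$, locally uniformly in time, to $L^\infty\Hh$ solutions with data $u_0$. Such a solution is unique, by the Hardy--Littlewood--Sobolev bound
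\[
\|(|x|^{-1}*(f_1\bar f_2))f_3\|\les\|f_1\|\|f_2\|_{\Hh}\|f_3\|_{\Hh}.
\]
So $u^j(t)\to u(t)$ in $L^2_{\rm loc}$, and \eqref{weak} gives $w_\infty^j\rightharpoonup w_\infty$.

Along a subsequence, $|w_\infty^j|^2\rightharpoonup|w_\infty|^2+\nu$ as measures on $\overline\BB$, where $\nu\ge0$ has mass $\delta^2\|u_0\|^2$. Then $V_\infty^j\to V_\infty+V_*$ in $L^1(\BB)$, with $V_*=|y|^{-1}*\nu>0$. Consequently $F^j(t)\rightharpoonup\widetilde F(t):=e^{-i\lam V_*(v)\log t}F(t)$, and
\[
\|\widetilde F(t)-\widetilde F(n)\|\le\tfrac12\|u_0\|\qquad(t\ge n).
\]
But $F(t)$ converges by Theorem \ref{T1}, and $V_*>0$. So the averages of $\widetilde F(t)$ with respect to $\log t$ tend to $0$. This contradicts $\|\widetilde F(n)\|=\|u_0\|$.
\end{proof}

\subsection{Approximate solutions}
Let $b$ be smooth and supported in a fixed compact subset of $\BB$. Regard $p$ as a function of $x/t$. Direct computation gives
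\begin{gather}
(D-p)\cT_tb=t^{-1}\cT_t(Db),\label{Dp}\\
(\om-i\partial_t)\cT_tb=\cL\cT_tb-i\cT_t\partial_tb,\qquad\cL=\om-t^{-1}\mathcal A-\sqrt{1-|x/t|^2}.\notag
\end{gather}
Therefore
\begin{equation}\label{test}
\frac d{dt}(w,b)=-i(u,\cL\cT_tb)+\Big(w,\partial_tb-\frac{i\lam}tVb\Big).
\end{equation}

\begin{lemma}\label{WKB}
For $t\geq1$, with constants depending on the compact set,
\begin{gather}
|(f,\cL\cT_tb)|\les t^{-1}\big(\|(Y-v)f\|+t^{-1}\|f\|\big)\|b\|_{H^1},\label{W1}\\
\|\cL\cT_tb\|\les t^{-2}\|b\|_{H^2},\qquad\|e^{it\om}\cT_tb-J^{-1}b\|\les t^{-1}\|b\|_{H^2}.\label{W2}
\end{gather}
\end{lemma}
\begin{proof}
We use the calculus with $\ell=t$ and $y=x/t$. Take $\chi\in C_c^\infty(\BB)$ equal to $1$ near the compact set. Take a smooth map $m:\R^d\to\mathbb S^d$, constant at infinity and equal to $(y,\sqrt{1-|y|^2})$ near $\operatorname{supp}\chi$. Let $n=(v,\om^{-1})$. Since $|m|=|n|=1$ and $\om n=(D,1)$,
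\[
\cL\cT_tb=\tfrac12\sum_j(m_j-n_j)\om(m_j-n_j)\cT_tb+\tfrac14\sum_j[m_j,[m_j,\om]]\cT_tb .
\]
The last term is $O(t^{-2}\|b\|)$ in $L^2$. Near $\operatorname{supp}\chi$, the symbols satisfy
\[
\om(m-n)=(\om-\bra p)m-(\xi-p,0),\qquad\om-\bra p=\frac{\xi+p}{\om+\bra p}\cdot(\xi-p).
\]
By \eqref{Dp} and the composition formula,
\begin{equation}\label{fac}
\om(m_j-n_j)\cT_tb=t^{-1}\sum_{|\alpha|\le1}C_{j\alpha}\cT_t\partial^\alpha b,\qquad C_{j\alpha}\in\Op S(1).
\end{equation}
Commuting $C_{j\alpha}$ with $\chi$ or with $m_j-n_j$ costs $O(t^{-1})$ in operator norm. Also $|\chi(m-n)|\les|Y-v|$ as symbols. So \eqref{W1} follows from \eqref{fac} and Lemma \ref{FP}(b). Applying \eqref{fac} twice gives the first bound in \eqref{W2}.

For $b$ independent of $t$ we have $\partial_t(e^{it\om}\cT_tb)=ie^{it\om}\cL\cT_tb$. Hence $e^{it\om}\cT_tb$ converges at the stated rate. The limit is $J^{-1}b$, because stationary phase gives $\cT_t^*e^{-it\om}f\to Jf$ locally uniformly on $\BB$ when $\widehat f\in C_c^\infty$.
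\end{proof}

\subsection{Proof of Proposition \ref{scat}(a)}
By dyadic summation we may assume $t\in[T,2T]$. Put $\ve=T^{-1/10}$. We first remove the small set of velocities near which the mass concentrates. Let
\[
\mathfrak m(t,y)=\int\zeta\Big(\frac{y-y'}{2\ve}\Big)\rho_t(y')\,dy' .
\]
By Lemma \ref{useful}(b), $|\partial_t\mathfrak m|\les(T\ve)^{-1}$ on $\BB$. Choose $O(\ve^{-4/3})$ times $t_i\in[T,2T]$ with spacing at most $T\ve^{4/3}$, and put
\[
S=\sum_i\mathfrak m(t_i,\cdot),\qquad\eta=\zeta(\ve^{-1/3}S),
\]
where $\zeta$ is regarded as a function of the radius. Since $\int S\les\ve^{2/3}$, we have $\|(1-\eta)g\|\les\ve^{1/6}$. On $\BB\cap\operatorname{supp}\eta$ we have $\mathfrak m(t,y)\les\ve^{1/3}$ for all $t\in[T,2T]$.

Split $V_{<t^{-1/10}}$ into the contributions of $|y-y'|\le T^{-2}$ and of $T^{-2}<|y-y'|\le\ve$. The first is $O(T)$ in $L^\infty$ and $O(T^{-2})$ in $L^1$. By Cauchy--Schwarz, the square of the second is at most
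\[
\mathfrak m(t,y)\int_{T^{-2}<|y-y'|\le\ve}|y-y'|^{-2}\rho_t(y')\,dy' .
\]
Since $d\ge2$, we conclude that
\[
\|\eta V_{<t^{-1/10}}\|_{L^2(\BB)}^2\les T^{-1}+\ve^{1/3}\log T .
\]

Now take $b=e^{iB}\eta g$ in \eqref{test}. For $|\alpha|\le2$ we have $|\partial^\alpha B|\les\ve^{-1-|\alpha|}$ and $|\partial^\alpha\eta|\les\ve^{-3|\alpha|}$. Hence $\|b\|_{H^2}\les\ve^{-6}$, and \eqref{W2} gives
\[
\Big|\frac d{dt}(w,b)\Big|\les T^{-2}\ve^{-6}+T^{-1}\ve^{1/7}.
\]
Integrating and replacing $\eta g$ by $g$ proves \eqref{weak}. Finally, \eqref{W2} gives
\[
\big(e^{-iB(t,v)}e^{it\om}u,J^{-1}g\big)=(w,e^{iB}g)+O(t^{-1}t^{2/5}),
\]
which proves the last assertion.\qed

\subsection{Proof of Proposition \ref{scat}(b)}
Let $\fe(t)=\|(Y-v)u(t)\|+t^{-1}$, so that $\fe\in L^2(1,\infty)$. We let $T\to\infty$ along a sequence with $T\fe(T)^2\to0$, and put $r_0=T^{-1/2}$. Three parameters $N,L\gg1$ and $\delta\ll1$ are fixed before $T$.

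\smallskip\noindent\textit{Step 1: Smoothing the profile.}
Let $u_N=\zeta(D/N)u(T)$, so that $\|u(T)-u_N\|\les N^{-1/2}$. Choose $\chi\in C_c^\infty(\BB)$ with $0\le\chi\le1$ and $\chi=1$ near $\{v(\xi):|\xi|\le N\}$. The symbols $(1-\chi(y))\zeta(\xi/N)$ and $\chi(y)\zeta(\xi/N)(\xi-p(y))$ are $O_N(|Y-v|)$. By Lemma \ref{FP}(b),
\[
\|(1-\chi)u_N\|+\|(D-p)\chi u_N\|\les_N\fe(T).
\]
By \eqref{Dp}, $\chi u_N=\cT_Tw_N$ with $\|\nabla w_N\|=o(r_0^{-1})$. Let $\vartheta\geq0$ be a standard mollifier supported in $|y|\le r_0$, and put $g_0=\vartheta*(\chi w(T))$. Then
\[
\|u(T)-\cT_Tg_0\|\le CN^{-1/2}+o(1),\qquad|g_0|^2\le\vartheta*\rho_T,\qquad\|\nabla g_0\|\les r_0^{-1}.
\]

\smallskip\noindent\textit{Step 2: Truncation.}
Put $U=(r_0^2+|y|^2)^{-1/2}*\rho_T$ and $g=\zeta(U/L)g_0$. We have $|\nabla U|\le U/r_0$ and $\int U|g_0|^2\les T\cP(T)\les1$. Hence
\begin{equation}\label{g}
\|u(T)-\cT_Tg\|\le C(N^{-1/2}+L^{-1/2})+o(1),\qquad\|g\|\le\|u_0\|,\qquad\|\nabla g\|\les r_0^{-1}.
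\end{equation}
On $\operatorname{supp}g$ we have $U\le L$. So a ball of radius $r\ge r_0$ centered there has $\rho_T$-mass $O(Lr)$. In particular $|g|^2\les Lr_0^{1-d}$, and
\begin{equation}\label{Morrey}
\sup_{y'}\int_{|y-y'|\le r}|g(y)|^2dy\les Lr\min(1,r/r_0)\qquad(r>0).
\end{equation}
For $\ve\le r_0$, dyadic summation in \eqref{Morrey} gives $\int V_{<\ve}|g|^2\les L\ve/r_0$ at every time.

Let $\mathfrak m_r(y)$ be the $\rho_t$-mass of the ball of radius $r$ about $y$. By \eqref{Morrey} and \eqref{dec},
\[
\int\mathfrak m_r^2|g|^2\les Lr\iint_{|y'-y''|\le2r}\rho_t(y')\rho_t(y'')\les Lr^2 .
\]
Also $|\nabla V_{>\ve}|\les\sum r^{-2}\mathfrak m_r$, where the sum runs over $r=2^j\ve$, $j\ge0$. We obtain
\begin{equation}\label{V}
\|g\nabla V_{>\ve}\|\les L^{1/2}\ve^{-1},\qquad
\int|w||g|V_{<\ve}\le\Big(\int V\rho_t\Big)^{1/2}\Big(\int V_{<\ve}|g|^2\Big)^{1/2}\les\Big(\frac{L\ve}{r_0}\Big)^{1/2}.
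\end{equation}

\smallskip\noindent\textit{Step 3: No loss of mass.}
For $t\ge T$ set
\[
\ve(t)=\delta r_0(T/t)^{1/4},\qquad\widetilde B(t)=\lam\int_T^tV_{>\ve(s)}(s)\frac{ds}s,\qquad b=e^{i\widetilde B}g .
\]
By \eqref{g} and \eqref{V}, $\|b(t)\|_{H^1}\les L^{1/2}/\ve(t)$. For large $T$, the support of $b$ lies in a compact subset of $\BB$ depending only on $N$. Hence \eqref{test}, \eqref{W1} and \eqref{V} give
\begin{align*}
\sup_{t\ge T}|(w(t),b(t))-(w(T),g)|&\le C_NL^{1/2}\int_T^\infty\frac{\fe(t)}{t\ve(t)}\,dt+C\int_T^\infty\Big(\frac{L\ve(t)}{r_0}\Big)^{1/2}\frac{dt}t\\
&\le C_NL^{1/2}\delta^{-1}\|\fe\|_{L^2(T,\infty)}+C(L\delta)^{1/2}.
\end{align*}
The difference $\widetilde B(t)-B(t)$ converges in $L^1(\BB)$, because $\|V_{<\ve}\|_{L^1}\les\ve$ for $\ve\le1$. So $(w(t),b(t))\to(w_\infty,g')$ for some $g'$ with $|g'|=|g|$. Together with \eqref{g}, this gives
\[
\|w_\infty\|\|u_0\|\ge\|u_0\|^2-C\big(N^{-1/2}+L^{-1/2}+(L\delta)^{1/2}\big)-o(1).
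\]
Let $T\to\infty$, then $\delta\to0$, and finally $L,N\to\infty$. We obtain $\|w_\infty\|=\|u_0\|$. Consequently $e^{-iB}w\to w_\infty$ strongly, and $\rho_t\to|w_\infty|^2$ in $L^1(\R^d)$.

\smallskip\noindent\textit{Step 4: The logarithmic phase.}
Lemma \ref{FP}(b) gives $\|u\|_{L^2(|x|\ge2t)}\les\fe(t)$. Hence $\|\bra{x/t}^{-1}(x/t-v)u\|\les\fe(t)$. Fix $y\in\BB$ and $\ve\le1$, and apply Lemma \ref{useful}(b) to $K_{>\ve}(y-x/t)$. This gives
\[
|\partial_tV_{>\ve}(t,y)|\les\ve^{-3}t^{-1}\fe(t).
\]
By Step 3, $V_{>\ve}(t,y)\to K_{>\ve}*|w_\infty|^2(y)$ as $t\to\infty$. Integrating from $t$ to $\infty$, we get
\[
\|V_{>\ve}(t)-V_\infty\|_{L^1(\BB)}\les\ve^{-3}t^{-1/2}+\ve .
\]
With $\ve=t^{-1/10}$, the right side is integrable against $dt/t$. Thus $B(t)-\lam V_\infty\log t$ converges in $L^1(\BB)$.\qed

\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001).
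\bibitem{BFG} S. Breteaux, J. Faupin and V. Grasselli, \emph{Propagation estimates for the boson star equation}, arXiv:2512.20718.
\bibitem{CO} Y. Cho and T. Ozawa, \emph{On the semirelativistic Hartree-type equation}, SIAM J. Math. Anal. 38 (2006).
\bibitem{FJL} J. Fr\"ohlich, B. L. G. Jonsson and E. Lenzmann, \emph{Boson stars as solitary waves}, Comm. Math. Phys. 274 (2007).
\bibitem{GV} J. Ginibre and G. Velo, \emph{On a class of non linear Schr\"odinger equations with non local interaction}, Math. Z. 170 (1980).
\bibitem{Gr} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990).
\bibitem{HN} N. Hayashi and P. I. Naumkin, \emph{Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations}, Amer. J. Math. 120 (1998).
\bibitem{Hir} H. Hirata, \emph{Large time behavior of solution for Hartree equation with long range interaction}, Tokyo J. Math. 18 (1995).
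\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem{IT} M. Ifrim and D. Tataru, \emph{Global bounds for the cubic nonlinear Schr\"odinger equation (NLS) in one space dimension}, Nonlinearity 28 (2015).
\bibitem{KP} J. Kato and F. Pusateri, \emph{A new proof of long-range scattering for critical nonlinear Schr\"odinger equations}, Differential Integral Equations 24 (2011).
\bibitem{KLY} S. Kwon, K. Lee and C. Yang, \emph{The modified scattering of 2 dimensional semi-relativistic Hartree equations}, arXiv:2307.15886.
\bibitem{LY} K. Lee and C. Yang, \emph{Long-range scattering for 2D Dirac--Hartree equations}, arXiv:2608.12672.
\bibitem{Len} E. Lenzmann, \emph{Well-posedness for semi-relativistic Hartree equations of critical type}, Math. Phys. Anal. Geom. 10 (2007).
\bibitem{Pus} F. Pusateri, \emph{Modified scattering for the boson star equation}, Comm. Math. Phys. 332 (2014).
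\bibitem{Xie} M. Xie, \emph{Modified scattering for the 3D Hartree equation with singular external potentials}, arXiv:2610.32939.
\end{thebibliography}
\end{document}
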